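\documentclass[leqno,11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{\indent\sc Theorem}[section]
\newtheorem{lemma}[theorem]{\indent\sc Lemma}
\newtheorem{proposition}[theorem]{\indent\sc Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{\indent\sc Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\dd}{\mathfrak d}
\newcommand{\ep}{\varepsilon}
\newcommand{\cB}{\mathcal B}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cM}{\mathcal M}
\newcommand{\cT}{\mathcal T}
\newcommand{\cU}{\mathcal U}
\newcommand{\cV}{\mathcal V}

\title{Global existence for nonlinear elastic waves in a clamped half-space under the null condition}
\author{Claude}
\date{Autonomous unpublished manuscript}

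\begin{document}
\maketitle

\begin{abstract}
We consider three-dimensional isotropic hyperelastic waves in a half-space, with zero displacement on the boundary. Under the null condition of Agemi and Sideris, small, smooth, compactly supported data give global solutions. The displacement gradient decays like $t^{-1}$, and the solution scatters. Such results were known in the whole space and outside a bounded nontrapping obstacle. In a half-space the waves never leave the boundary, which converts pressure waves into shear waves and limits their angular regularity. We commute only with tangential translations and the scaling field, and combine a normal form, an expansion in reflected plane waves, and a fixed-time estimate of ghost weight type.
\end{abstract}

\section{Introduction}

In \cite{Ag} and \cite{Si2} (see also \cite{Si1}), Agemi and Sideris considered a homogeneous, isotropic, hyperelastic body filling $\R^3$. Its displacement $u(t,x)\in\R^3$ solves
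\begin{equation}\label{eq}
\partial_t^2u=\dv DW(\nabla u).
\end{equation}
Here $(\nabla u)_{il}=\partial_lu^i$. The stored energy $W$ is smooth near the zero matrix, and $W(OXO^T)=W(X)$ for $O\in SO(3)$. Constants, $\tr X$ and $(\tr X)^2-\tr X^2$ do not contribute to \eqref{eq}, so we may normalize $W$ by
\begin{equation}\label{W}
W(X)=\tfrac12c_2^2|X|^2+\tfrac12(c_1^2-c_2^2)(\tr X)^2+O(|X|^3).
\end{equation}
We always assume that the pressure and shear speeds satisfy $c_1>c_2>0$. Their result reads as follows.

\begin{theorem}[Agemi, Sideris]\label{AS}
Assume the null condition
\begin{equation}\label{null}
\frac{d^3}{ds^3}W(s\,e_1\otimes e_1)\Big|_{s=0}=0.
\end{equation}
Then every sufficiently small multiple of given $C_0^\infty(\R^3)$ data generates a global smooth solution of \eqref{eq} in $\R^3$.
\end{theorem}

\begin{remark}
Condition \eqref{null} says that pressure waves are not genuinely nonlinear at the reference state. Without it, small solutions can break down \cite{J1}, although they exist almost globally \cite{J2,KS}.
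\end{remark}

The regularity required of the data was lowered by Zha and Peng \cite{ZP} and, for radial data, by Hidano and Zha \cite{HZ}. Outside a bounded nontrapping obstacle with the Dirichlet condition, Metcalfe \cite{Me} proved almost global existence, and Metcalfe and Thomases \cite{MT} proved global existence under the null condition. These exterior results use the boundedness of the obstacle: local energy decays near it, and away from it the whole-space estimates are available.

The purpose of this paper is to solve the global existence problem for the basic domain with an unbounded boundary, the half-space $\Omega=\{x\in\R^3:x_3>0\}$:
\begin{equation}\label{ibvp}
\begin{cases}
\partial_t^2u=\dv DW(\nabla u),& t>0,\ x\in\Omega,\\
u=0,& t>0,\ x\in\partial\Omega,\\
u(0)=u_0,\quad \partial_tu(0)=u_1.
\end{cases}
\end{equation}
We know of no earlier global, or almost global, existence theorem for \eqref{ibvp}. We call the data \emph{compatible} if all the derivatives $\partial_t^ku(0)$, computed from the equation, vanish on $\partial\Omega$. This is automatic for data in $C_0^\infty(\Omega)$. We write $\partial=(\partial_t,\nabla)$ and
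\[
A=-c_2^2\Delta-(c_1^2-c_2^2)\nabla\dv .
\]

\begin{theorem}\label{main}
There is an integer $N$ with the following property. Assume \eqref{null}, and let $R_*>0$. Then there are $\ep_0,C>0$, depending on $W$ and $R_*$, such that for compatible data $u_0,u_1\in C^\infty(\overline\Omega)$ supported in $\{|x|\le R_*\}$ with
\[
\ep:=\|u_0\|_{H^{N+1}(\Omega)}+\|u_1\|_{H^N(\Omega)}\le\ep_0,
\]
the problem \eqref{ibvp} has a unique solution $u\in C^\infty([0,\infty)\times\overline\Omega)$. It satisfies
\begin{equation}\label{decay}
\|\nabla u(t)\|_{W^{1,\infty}(\Omega)}\le\frac{C\ep}{1+t},\qquad
\|\partial u(t)\|_{H^N(\Omega)}\le C\ep(1+t)^{C\ep}.
\end{equation}
Moreover, there is a finite energy solution $u_\infty$ of $\partial_t^2u_\infty+Au_\infty=0$, $u_\infty|_{\partial\Omega}=0$, such that
\begin{equation}\label{scat}
\|\partial(u-u_\infty)(t)\|_{L^2(\Omega)}\le C\ep(1+t)^{-11/15}.
\end{equation}
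\end{theorem}

Thus the clamped plane requires no condition on the material beyond that of Theorem \ref{AS}, and no symmetry of the data. Our value of $N$ is very large and has not been optimized. The traction-free boundary, which carries Rayleigh waves, is not covered.

The problem cannot be reduced to $\R^3$ by reflection, because under $x_3\mapsto-x_3$ the tangential and normal components of $u$ must have opposite parities. Two of the three rotation fields do not preserve the boundary condition, and the loss of angular regularity is real. A pressure wave running along the boundary keeps emitting a shear wave, the head wave, into the region between the two cones $|x|=c_jt$ (see \cite{Ac}). Correspondingly, the reflection coefficients have a square root singularity at the critical angle, and just fail to have one derivative in $L^2$.

We proceed as follows. The highest energy, built with the scaling field, is allowed to grow slowly. The only quadratic term which is not small on the cones is the pressure generated by two shear waves. We remove it by a normal form adapted to the boundary condition. The remaining source is split into an early and a recent part. The early part produces waves with almost one angular derivative. Here the singularity at the critical angle is controlled because, by scaling regularity and finite speed of propagation, grazing pressure waves can only be generated close to the boundary. The recent part produces waves with small energy, for which a flux identity gains a power of $t$ near the cones.

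Several ingredients come from earlier work. The use of the scaling field in place of Lorentz boosts is due to Klainerman and Sideris \cite{KS}, and the splitting into radial and transverse polarizations to Sideris \cite{Si2}. Anderson \cite{An} and Wang \cite{Wa} use the scaling field for systems that lack rotations. Normal forms go back to Shatah \cite{Sh}, and weighted estimates for wave profiles appear in Pusateri and Shatah \cite{PS}. The flux identity is a fixed-time version of Alinhac's ghost weight estimate \cite{Al}. Eigenfunction expansions in an elastic half-space are classical; see \cite{DG} for the free boundary.

Section 2 contains the null structure, an interpolation lemma, and the plane wave expansion. In Section 3 we deduce Theorem \ref{main} from a linear estimate, which is proved in Section 4. The expansion is verified in the Appendix.

\section{Preliminaries}

From now on the data are given at $t=1$. We write $x=(x',x_3)$, $r=|x|$, $\theta=x/r$, $\langle z\rangle=(1+|z|^2)^{1/2}$ and $\|\cdot\|_p=\|\cdot\|_{L^p}$. The dot product of complex vectors is bilinear. Implicit constants depend only on $W$ and $R_*$. We fix a real $\chi\in C_0^\infty(-1,1)$ equal to $1$ on $[-\frac12,\frac12]$, and
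\[
\sigma=\tfrac{11}{15},\quad \gamma=10^{-3},\quad \delta=10^{-4},\quad M=2\cdot10^5,\quad n=10^9,\quad N=2n.
\]
At time $t$ our solutions will be supported in
\[
B_t=\{x\in\overline\Omega:|x|\le c_1t+R_*+\log t\}.
\]

Let $S=t\partial_t+x\cdot\nabla$. By $Z^a$ we denote a product of $|a|$ fields from $\{\partial_t,\partial_1,\partial_2,S\}$, all of which are tangent to the boundary. We write $\Gamma^a$ if $\partial_3$ is also allowed. If $v^{(a)}$ denotes $Z^av$ with each $S$ replaced by $S-1$, then $\partial v^{(a)}=Z^a\partial v$.

For vector fields $v,m$ and a scalar $\psi$, define $H[v,\psi,m]=(h,h_0,h_1)$ by
\begin{equation}\label{H}
h=(\partial_t^2+A)v-\nabla\psi,\qquad h_0=\partial_t\psi+c_2\dv m,\qquad h_1=\partial_tm+c_2\nabla\psi .
\end{equation}
A real smooth triple $(v,\psi,m)$ on $[1,T]\times\overline\Omega$ is \emph{admissible} if it vanishes near $t=1$, is supported in $B_t$ at time $t$, and $v,\psi,\nabla\psi,m$ vanish on $\partial\Omega$. Then $(v^{(a)},Z^a\psi,Z^am)$ is admissible as well. Its $H$ is $Z^aH[v,\psi,m]$ with each $S$ replaced by $S+1$.

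We next measure how far a matrix is from the gradient of an outgoing polarized wave. For $y\in\R^3$ put
\[
P_1(y)=y\otimes y,\qquad P_2(y)=I-y\otimes y,\qquad \Pi_j(y)X=P_j(y)X\,(y\otimes y).
\]
At a point $(t,x)$, let $y_j=x/(c_jt)$ and $q=\min_j|r-c_jt|$. With $j$ the first index attaining this minimum, set
\[
\dd(X)=t^{-1}\langle q\rangle|X|+|X-\Pi_j(y_j)X|.
\]
This is a norm in $X$. On $B_t$ we have $\dd(X)\lesssim|X|$, and for \emph{each} $l=1,2$
\begin{equation}\label{dd}
\dd(X)\lesssim\bigl(t^{-1}+\bigl|1-|y_l|^2\bigr|\bigr)|X|+|X-\Pi_l(y_l)X|,
\end{equation}
because $|1-|y_l|^2|\gtrsim1$ if $l\ne j$.

For a unit vector $\theta$, the cubic form $p\mapsto D^3W(0)[p\otimes\theta]^3$ is invariant under rotations about $\theta$. It is therefore a combination of $(p\cdot\theta)^3$ and $(p\cdot\theta)|P_2(\theta)p|^2$, with coefficients independent of $\theta$. By \eqref{null},
\begin{equation}\label{cubic}
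D^3W(0)[p\otimes\theta]^3=3\kappa\,(p\cdot\theta)|P_2(\theta)p|^2
\end{equation}
for a constant $\kappa$. Fix $\varphi\in C_0^\infty(0,c_1)$ with $\varphi(c_2)=1$. To a solution $u$ we associate
\[
\psi_u=\tfrac\kappa2\varphi(r/t)|\partial_ru|^2,\qquad
\cM=\{\partial_x^\alpha Z^a\nabla u:|\alpha|\le1,\ |a|\le n+1\}.
\]
Since $\partial_r$ is tangent to $\partial\Omega$, both $\psi_u$ and $\nabla\psi_u$ vanish there.

\begin{lemma}\label{Lnull}
Let $u$ solve \eqref{eq}, with support in $B_t$, with $\nabla u$ small, and with $|X|\le1/t$ for all $X\in\cM$. Then for $|a|\le n$
\[
|Z^aH[u,\psi_u,\theta\psi_u]|\lesssim\sum_{X,\tilde X\in\cM}|X|\,\dd(\tilde X).
\]
\end{lemma}

\begin{proof}
Put $z=x/t$ and use $\partial_t=t^{-1}S-z\cdot\nabla$. Then $H$ is the sum of a bilinear term $Q(z)[\nabla u,(\partial_l\nabla u)_l]$, of terms $t^{-1}Q'(z)[\nabla u,S^k\nabla u]$ with $k\le1$, and of terms which are at least cubic. The coefficients are smooth in $z$. With summation over $l$ and $g_l=\kappa\varphi(|z|)\,X\theta\cdot Y_l\theta$, the three components of $Q(z)[X,(Y_l)_l]$ are
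\[
\bigl(D^3W(0)[e_i\otimes e_l,X,Y_l]-g_i\bigr)_i,\qquad (c_2\theta_l-z_l)g_l,\qquad (c_2e_l-z_l\theta)g_l.
\]
Polarizing \eqref{cubic}, we see that all three vanish if
\begin{equation}\label{pol}
z=c_j\theta,\qquad X=p\otimes\theta,\qquad Y_l=\theta_l\,\tilde p\otimes\theta,\qquad p,\tilde p\in\operatorname{Ran}P_j(\theta).
\end{equation}

Now apply $Z^a$. The field $S$ annihilates functions of $z$, and a translation falling on them gives a factor $O(1/t)$. Hence, up to terms bounded by $t^{-1}|X||\tilde X|$, we obtain a sum of expressions $Q(z)[X,(Y_l)_l]$ with $X\in\cM$ and $Y_l=\partial_l\nabla u^{(b)}\in\cM$.

Let $j$ be as in the definition of $\dd$, so that $|z-c_j\theta|+|y_j-\theta|\lesssim q/t$. Then $X=P_j(\theta)X\theta\otimes\theta+O(\dd(X))$, and the same holds for each $Y_l$. The symmetry $Y_le_k=Y_ke_l$ gives
\[
Y_l\theta=\sum_k\theta_kY_ke_l=\theta_l\tilde p+O\Bigl(\sum_k\dd(Y_k)\Bigr),\qquad \tilde p=\sum_k\theta_kP_j(\theta)Y_k\theta .
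\]
So \eqref{pol} holds up to errors of the required size.
\end{proof}

Sources are measured in $L^2$ and on slabs:
\[
\|g\|_\sharp=\sup_{e\in S^2,\ s\in\R,\ \ell\ge1}\ell^{-1/2}\int_{\Omega\cap\{|x\cdot e-s|\le\ell\}}|g|\,dx,\qquad
[g]_t=t^\sigma\|g(t)\|_2+\|g(t)\|_\sharp .
\]
If $g$ is supported in $B_t$, then
\begin{equation}\label{slab}
\|g\|_1\lesssim t^{1/2}\|g\|_\sharp,\qquad \|g\|_\sharp\lesssim t\|g\|_2 .
\end{equation}

\begin{lemma}\label{Lint}
Let $g$ be smooth and compactly supported in $[1,T]\times\overline\Omega$, and zero near $t=1$. If $[Z^ag]_t\le t^{-1-2\gamma}$ for $|a|\le n$ and $[Z^ag]_t\le t$ for $|a|\le N-1$, then $[Z^ag]_t\lesssim t^{-1-\gamma}$ for $|a|\le n+1+M$.
\end{lemma}

\begin{proof}
Extend $g$ by zero to $t<1$. Put $\mu=(2+2\gamma)/(n-1)$ and
\[
a_k=\sup_{1\le t\le T}\max_{|a|\le k}t^{1+2\gamma-\mu(k-n)}[Z^ag]_t<\infty .
\]
Our norms change by bounded factors under the backward flow of any field $Z$ for a parameter length at most $1$. Taylor's formula along this flow, with step $st^{-\mu}$, gives $a_k\lesssim s^{-1}a_{k-1}+sa_{k+1}$ for $0<s\le1$. By induction, $a_k\le C_sa_n+sa_{k+1}$ for every $s>0$ and $n<k<N-1$. Hence $a_k\lesssim a_n+a_{N-1}\le2$. Finally, $\mu(M+1)\le\gamma$.
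\end{proof}

The operator $A$ with domain $H^2\cap H_0^1(\Omega)$ is self-adjoint, nonnegative and injective. We set $\Lambda=A^{1/2}$, so that $\|\Lambda g\|_2\sim\|\nabla g\|_2$. We use the elliptic regularity theory of Agmon, Douglis and Nirenberg \cite{ADN}. After scaling, their estimate states that
\begin{equation}\label{ADN}
\|\nabla^{k+2}g\|_{p}\le C_{k,p}\|\nabla^kAg\|_{p},\qquad k\ge0,\quad 2\le p<\infty,
\end{equation}
for $g\in\bigcap_kH^k(\Omega)$ vanishing on $\partial\Omega$.

We now describe the reflected plane waves. Fix $j\in\{1,2\}$. For $\xi\in\R^3$ with $\xi_3\ne0$ put
\[
\omega=\xi/|\xi|,\qquad\lambda=c_j|\xi|,\qquad\eta=\omega'/c_j,\qquad
\zeta_l=(c_l^{-2}-|\eta|^2)^{1/2}\in[0,\infty)\cup i[0,\infty).
\]
The numbers $\zeta_1,\zeta_2$ are real, except that $\zeta_1$ is imaginary when $j=2$ and $\xi$ lies in
\[
D=\{|\omega'|>c_2/c_1\}.
\]
Let $k_0=\omega/c_j$. For $l=1,2$, let $k_l=(\eta,-\zeta_l\operatorname{sgn}\xi_3)$ if $\zeta_l$ is real, and $k_l=(\eta,\zeta_l)$ otherwise. In all cases $|k_1\cdot k_2|\ge c_1^{-2}$. Define
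\[
R_0=-I,\qquad R_1=\frac{k_1\otimes k_2}{k_1\cdot k_2},\qquad R_2=I-R_1,
\]
\[
\Psi_j(x,\xi)=-\sum_{l=0}^2e^{i\lambda k_l\cdot x}R_lP_j(\omega),\qquad
\cF_jg(\xi)=\int_\Omega\Psi_j(y,\xi)^*g(y)\,dy\in\operatorname{Ran}P_j(\omega).
\]
The range of $R_1$ is spanned by $k_1$, and $k_2\cdot R_2p=0$ for all $p$. Thus $A\Psi_j=\lambda^2\Psi_j$, and $\Psi_j=0$ on $\partial\Omega$.

Since $k_j-k_0=O(\omega_3)$, we have $R_{3-j}P_j=O(\omega_3)$, and $\Psi_j\to0$ as $\omega_3\to0$. Therefore, for $g\in C_0^\infty(\overline\Omega)$, the function $\cF_jg$ is continuous on $\R^3\setminus0$ and \emph{vanishes on} $\{\xi_3=0\}$. It is smooth off this plane and the critical cone $\partial D$.

Put $\rho=1$ if $j=1$, and $\rho=|\zeta_1|$ if $j=2$. The functions $k_l,R_l$ are bounded and homogeneous of degree $0$. Off the plane and the critical cone,
\begin{equation}\label{coef}
|\nabla_\xi k_l|+|\nabla_\xi R_l|\lesssim(\lambda\rho)^{-1},\qquad\text{and}\qquad
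|\nabla_\xi(\lambda k_l)|\lesssim1\ \text{ unless }(j,l)=(2,1).
\end{equation}
A \emph{block} is a set $\cB=\{\lambda_0\le\lambda<2\lambda_0,\ \rho_0\le\rho<2\rho_0\}$ with $\lambda_0,\rho_0\in2^{\mathbb Z}$. For $j=2$,
\[
c_1^2(\lambda\zeta_1)^2=c_2^2\xi_3^2-(c_1^2-c_2^2)|\xi'|^2 .
\]
It follows that each line $\xi'=\text{const}$ meets $\cB$ in a set of length $O(\lambda_0\rho_0^2)$, and that $|\cB|\lesssim\lambda_0^3\rho_0^2$.

\begin{lemma}\label{LL2}
Let $I_lg(\xi)=\int_\Omega e^{-i\lambda\overline{k_l}\cdot y}g(y)\,dy$. Then
\begin{equation}\label{T1}
\bigl\|\,|R_lP_j|\,I_lg\bigr\|_{L^2(\R^3)}\lesssim\|g\|_2 .
\end{equation}
If $j=2$ and $g$ is supported in $\{y_3\le Y\}$, then
\begin{equation}\label{T2}
\|I_1g\|_{L^2(\cB)}\lesssim\min\{1,(Y\lambda_0)^{1/2}\rho_0\}\|g\|_2 .
\end{equation}
If $j=2$ and $b$ is supported in $D\cap\{\rho\le\rho_*(\xi')\}$, then for $p=0,1$
\begin{equation}\label{T3}
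\Bigl\|\int e^{i\lambda k_1\cdot x}(\lambda\rho x_3)^p\,b(\xi)\,d\xi\Bigr\|_{L^2(\Omega)}\lesssim\|\rho_*^{1/2}b\|_2 .
\end{equation}
\end{lemma}

\begin{proof}
Where $k_l$ is real, $I_lg$ is the Fourier transform of $1_\Omega g$ at $\lambda k_l$. For fixed $\xi'$ we have $|d\xi_3|\sim(\zeta_l/\zeta_j)|d(\lambda\zeta_l)|$. The factor $\zeta_l/\zeta_j$ is bounded unless $(j,l)=(1,2)$, and then it is compensated by $|R_2P_1|^2\lesssim\zeta_1^2$. So Plancherel's theorem applies.

On $D$ we have $e^{i\lambda k_1\cdot x}=e^{i\xi'\cdot x'-\lambda\rho x_3}$ and $\lambda\sim|\xi'|$. Summing over blocks gives
\[
\int_{D\cap\{\rho\le\rho_*\}}\|(\lambda\rho x_3)^pe^{-\lambda\rho x_3}\|_{L^2(0,\infty)}^2\,d\xi_3\lesssim\int_{D\cap\{\rho\le\rho_*\}}\frac{d\xi_3}{\lambda\rho}\lesssim\rho_* .
\]
Plancherel's theorem in $x'$ and the Cauchy--Schwarz inequality now give \eqref{T3}, and complete \eqref{T1} and the first bound in \eqref{T2}. The second bound in \eqref{T2} follows from Cauchy--Schwarz in $y_3$ and the length of the sections of $\cB$.
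\end{proof}

In particular, $\cF=(\cF_1,\cF_2)$ is bounded on $L^2$, and so is
\[
\cG(b_1,b_2)(x)=(2\pi)^{-3}\Bigl(\int e^{ix\cdot\xi}(b_1+b_2)\,d\xi-\int_De^{i\lambda k_1\cdot x}b_2\,d\xi\Bigr).
\]
In the last integral $j=2$.

\begin{lemma}\label{Lexp}
Let $g\in C_0^\infty(\overline\Omega)$, and let $\phi$ be continuous on $(0,\infty)$ with $\phi(\lambda)\cF g\in L^2$. Then $g$ lies in the domain of $\phi(\Lambda)$, and
\begin{equation}\label{exp}
\phi(\Lambda)g=\cG[\phi(\lambda)\cF g].
\end{equation}
For $\xi\in D_+=D\cap\{\xi_3>0\}$,
\begin{equation}\label{mirror}
\cF_2g(\xi)+\cF_2g(\xi',-\xi_3)=-\frac{2\omega_3}{c_2}\,\frac{e_3\cdot\cF_2g(\xi)}{k_1\cdot k_2}\,k_1 .
\end{equation}
\end{lemma}

The proof is given in the Appendix.

\section{Proof of Theorem \ref{main}}

We use the local theory of Dafermos and Hrusa \cite{DH} for the Dirichlet problem. Compatible data generate a unique local solution, which continues as long as $\nabla u$ stays in a small neighborhood of $0$ and the $L^2$ norms of its space-time derivatives up to order $N+1$ stay bounded. By finite speed of propagation, it suffices to apply this in bounded smooth domains which agree with $\Omega$ in a large ball. The usual energy estimates propagate all higher derivatives, so the solution is smooth. It has compact support at each time.

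Fix a smooth function $\beta(t)$ which is $0$ for $t\le3/2$ and $1$ for $t\ge2$. Set
\[
v=\beta u,\qquad\psi=\beta\psi_u,\qquad m=\theta\psi,\qquad H=H[v,\psi,m],\qquad
E(t)=\sum_{|a|\le N}\|\Gamma^a\partial u(t)\|_2 .
\]
The equation gives $E(1)\lesssim\ep$. Let $K$ be a large constant, and suppose that on $[1,T]$
\begin{align}
E(t)&\le K\ep t^\delta,\label{B1}\\
\|X(t)\|_\infty&\le K\ep t^{-1}\qquad(X\in\cM),\label{B2}\\
[Z^aH]_t&\le K\ep t^{-1-2\gamma}\qquad(|a|\le n).\label{B3}
\end{align}
This is true for $T$ close to $1$. We take $\ep_0$ so small that $K^2\ep\le1$ and $K\ep$ is small. We shall recover \eqref{B1}--\eqref{B3} with $K$ replaced by a constant independent of $K$ and $T$.

\begin{proposition}\label{Pen}
Under \eqref{B1} and \eqref{B2}, $u(t)$ is supported in $B_t$, and $E(t)\lesssim\ep t^{CK\ep}$.
\end{proposition}

\begin{proof}
The density $e=\frac12|\partial_tu|^2+W(\nabla u)$ satisfies $\partial_te=\dv(DW(\nabla u)^T\partial_tu)$. By \eqref{W} and Cauchy--Schwarz, the flux has modulus at most $(c_1+C|\nabla u|)e\le(c_1+1/t)e$. It vanishes on $\partial\Omega$. So the energy outside $B_t$ remains zero.

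Next we recover normal derivatives. For $k+|b|\le n$, interpolate between $\|Z^b\nabla u\|_\infty\le K\ep/t$ and $\|Z^b\nabla u\|_{W^{N-2-|b|,\infty}}\lesssim K\ep t^\delta$. The second bound enters with exponent at most $2/3$, so $\|\partial_3^kZ^b\nabla u\|_\infty\lesssim K\ep$. Hence the nonlinearity $F=(\partial_t^2+A)u$ satisfies $\|\Gamma^aF\|_2\lesssim K\ep E$ for $|a|\le N-1$. The equation expresses $\partial_3^2u$ through $F$ and second derivatives containing at most one $\partial_3$. Induction on the number of normal derivatives yields
\begin{equation}\label{normal}
E\lesssim\sum_{|a|\le N}\|\partial u^{(a)}\|_2+K\ep E,
\end{equation}
and the last term can be absorbed.

For $|a|\le N$, the function $u^{(a)}$ vanishes on $\partial\Omega$ and solves $\partial_t^2u^{(a)}=\dv Z^aDW(\nabla u)$. We write this as
\[
\partial_t^2u^{(a)}=\dv\bigl(D^2W(\nabla u)\nabla u^{(a)}\bigr)+F_a .
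\]
Each term of $F_a$ is bounded by a product of at least two factors $|\Gamma^b\nabla u|$ with $|b|\le N$. All factors but one are controlled by \eqref{B2}. Thus $\|F_a\|_2\lesssim K\ep t^{-1}E$. By \eqref{W} and \eqref{normal},
\[
\mathcal E=\sum_{|a|\le N}\int_\Omega\Bigl(|\partial_tu^{(a)}|^2+D^2W(\nabla u)[\nabla u^{(a)},\nabla u^{(a)}]\Bigr)dx\sim E^2 .
\]
Integration by parts gives $\mathcal E'\lesssim K\ep t^{-1}\mathcal E$, and Gronwall's inequality completes the proof.
\end{proof}

The main step is the following linear estimate, proved in Section 4. In it $(v,\psi,m)$ denotes an arbitrary admissible triple.

\begin{proposition}\label{Plin}
Let $(v,\psi,m)$ be admissible on $[1,T]$, and $H=H[v,\psi,m]$. Assume that
\begin{equation}\label{hyp}
[Z^aH]_t\le t^{-1-\gamma}\quad(|a|\le M),\qquad
\|\nabla v\|_{H^{30}}+t\|\psi\|_{H^{30}}+t^2\|\psi\|_\infty\le t^\delta .
\end{equation}
Let $X=\partial_x^\alpha\nabla v(t)$ with $|\alpha|\le1$, and let $1\le\tau\le t\le T$. Then $X=X^-+X^+$, where, with all norms taken in $B_t$,
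\begin{gather}
\|X^-\|_\infty\lesssim t^{-1},\qquad
\|\dd(X^-)\|_2\lesssim t^\delta\bigl(\tau^{1-\sigma}t^{-1}+t^{-3/4}\bigr),\qquad
\|X^-\|_{L^2(q\ge\tau)}\lesssim t^\delta\tau^{-\sigma},\label{early}\\
\|X^+\|_2+t^{1/2}\|X^+\|_\infty+t^{1/60}\|\dd(X^+)\|_{L^2(q\le t^{29/30})}\lesssim t^\delta\tau^{-\sigma}.\label{recent}
\end{gather}
If the assumptions hold for every $T$, then some finite energy solution $v_\infty$ of the homogeneous Dirichlet problem satisfies $\|\partial(v-v_\infty)(t)\|_{L^2(\Omega)}\lesssim t^{-\sigma}+\|m(t)\|_2$.
\end{proposition}

Taking $\tau=t$ and $\tau=d$, we obtain in particular
\begin{equation}\label{cons}
\|X\|_\infty\lesssim t^{-1},\qquad\|\dd(X)\|_2\lesssim t^{\delta-\sigma},\qquad
\|X\|_{L^2(q\ge d)}\lesssim t^\delta d^{-\sigma}\quad(1\le d\le t).
\end{equation}

\begin{proposition}\label{Psource}
Under \eqref{B1}--\eqref{B3}, the estimates \eqref{B2} and \eqref{B3} hold with $K$ replaced by a constant independent of $K$.
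\end{proposition}

\begin{proof}
Proposition \ref{Pen} and \eqref{B2} give $\|Z^aH\|_2\lesssim\ep$ for $|a|\le N-1$. Here the terms containing derivatives of $\beta$ occur only for $t\le2$, and undifferentiated $u$ is estimated by Poincar\'e's inequality. Thus, by \eqref{slab},
\begin{equation}\label{crude}
[Z^aH]_t\lesssim\ep t\qquad(|a|\le N-1).
\end{equation}
With the Sobolev inequality, this settles the case $t\le2$. Let $t\ge2$ from now on, so that $v=u$.

For $|a|\le n+1$, Moser's product inequality gives
\begin{equation}\label{aux}
\|\nabla v^{(a)}\|_{H^{30}}+t\|Z^a\psi\|_{H^{30}}+t^2\|Z^a\psi\|_\infty\lesssim(\ep+K^2\ep^2)t^\delta\lesssim\ep t^\delta
\end{equation}
on $[1,T]$. By \eqref{B3}, \eqref{crude} and Lemma \ref{Lint}, Proposition \ref{Plin} applies to the triples $(v^{(a)},Z^a\psi,Z^am)/(CK\ep)$. So every $X\in\cM$ satisfies \eqref{early}--\eqref{cons} with an extra factor $K\ep$.

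Let $G=|X|\,\dd(\tilde X)/(K\ep)^2$ with $X,\tilde X\in\cM$. Decompose $\tilde X$ with $\tau=t^{99/100}$, and put $d=t^{29/30}$. Then
\[
(K\ep)^2\|G\|_2\lesssim\|X\|_\infty\|\dd(\tilde X^-)\|_2+\|X\|_\infty\|\dd(\tilde X^+)\|_{L^2(q\le d)}+\|X\|_{L^2(q\ge d)}\|\tilde X^+\|_\infty .
\]
Since $3/4=\sigma+1/60$, it follows that
\[
\|G\|_2\lesssim t^{\delta-1-\sigma}\bigl(t^{-1/375}+t^{-1/60+11/1500}\bigr)+t^{2\delta-1/2}(d\tau)^{-\sigma}\lesssim t^{-1-\sigma-2\gamma}.
\]
For the slab norm take $d=t^{2/5}$. Every plane meets $\{q\le d\}$ in a set of area $O(td)$. Hence Cauchy--Schwarz and \eqref{cons} give
\[
\|G\|_\sharp\lesssim(td)^{1/2}\|G\|_2+\|G\|_{L^1(q\ge d)}\lesssim t^{-31/30}+t^{2\delta-77/75}\lesssim t^{-1-2\gamma}.
\]
By Lemma \ref{Lnull}, $[Z^aH]_t\lesssim K^2\ep^2t^{-1-2\gamma}\le\ep t^{-1-2\gamma}$ for $|a|\le n$. This improves \eqref{B3}.

Using the improved bound, \eqref{crude} and \eqref{aux}, we apply Lemma \ref{Lint} and Proposition \ref{Plin} once more, with $\ep$ in place of $K\ep$. The first estimate in \eqref{cons} then improves \eqref{B2}.
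\end{proof}

We can now finish the proof of Theorem \ref{main}. Choose $K$ large and then $\ep_0$ small. By Propositions \ref{Pen} and \ref{Psource}, the bounds \eqref{B1}--\eqref{B3} imply the same bounds with $K/2$. By continuity they hold on the whole interval of existence, so the solution is global and satisfies \eqref{decay}. The last assertion of Proposition \ref{Plin} gives \eqref{scat}, because $\|m\|_2=\|\psi\|_2\lesssim\ep t^{\delta-1}$. \qed

\section{Proof of Proposition \ref{Plin}}

We begin with the normal form. Let $c_*=c_1^2/(c_1^2-c_2^2)$, and put
\[
\tilde v=v-c_*A^{-1}\nabla\psi,\qquad
w=\cF\partial_tv+c_*c_2\lambda^{-2}\cF\nabla\dv m-i\lambda\bigl(\cF v-c_*\lambda^{-2}\cF\nabla\psi\bigr).
\]
Integration by parts gives $\cF\nabla\psi=O(\lambda)$, so $A^{-1}\nabla\psi$ is defined by Lemma \ref{Lexp}. Since $v$ and $\nabla\psi$ vanish on $\partial\Omega$,
\[
\cF Av=\lambda^2\cF v,\qquad -c_1^2\cF\nabla\Delta\psi=\cF A\nabla\psi=\lambda^2\cF\nabla\psi .
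\]
We differentiate $w$ and use \eqref{H}. The coefficient of $\cF\nabla\psi$ is $1-c_*+c_*c_2^2/c_1^2=0$, and we find
\begin{equation}\label{weq}
(\partial_t+i\lambda)w=\cT H:=\cF h+ic_*\lambda^{-1}\cF\nabla h_0+c_*c_2\lambda^{-2}\cF\nabla\dv h_1 .
\end{equation}
Both $\Psi_j$ and $h_1$ vanish on $\partial\Omega$, so we may move all derivatives onto $\Psi_j$. For each $j$ this gives
\begin{equation}\label{Tform}
\cT H=\sum_{l=0}^2\mu_l(\omega)\,I_lH,\qquad|\mu_l|\lesssim|R_lP_j|,\qquad|\nabla_\xi\mu_l|\lesssim(\lambda\rho)^{-1}.
\end{equation}
By \eqref{T1}, $\cT$ is bounded on $L^2$. The profile $f=(f_1,f_2)=e^{i\lambda t}w$ equals $\int_1^te^{i\lambda s}\cT H(s)\,ds$. Lemma \ref{Lexp} shows that
\begin{equation}\label{phys}
e^{it\Lambda}\bigl(\partial_tv+c_*c_2A^{-1}\nabla\dv m-i\Lambda\tilde v\bigr)=\cG f,\qquad
\phi(\Lambda)\tilde v=-\operatorname{Im}\cG[\phi(\lambda)\lambda^{-1}w]
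\end{equation}
for real, bounded, continuous $\phi$.

The first identity proves the scattering assertion. Indeed, $f(t)$ converges in $L^2$ at the rate $t^{-\sigma}$. Also $\|\nabla A^{-1}\nabla\psi\|_2\lesssim\|\psi\|_2$, and $\|A^{-1}\nabla\dv m\|_2\lesssim\|m\|_2$ by the argument for \eqref{Tform}.

Fix $t$ and $\tau$, and let $L=t^{\delta/10}$. We write
\begin{equation}\label{three}
v=\chi(\Lambda/L)\tilde v+v_1+v_2,\qquad v_1=c_*A^{-1}\nabla\psi,\qquad v_2=(1-\chi(\Lambda/L))\tilde v .
\end{equation}

\begin{lemma}\label{Lerr}
For $k=1,2$ we have $\|\nabla v_k\|_{H^1}\lesssim t^{\delta-1}$ and $\|\nabla v_k\|_{W^{1,\infty}}\lesssim t^{-1}$.
\end{lemma}

\begin{proof}
By \eqref{ADN}, \eqref{hyp} and the Gagliardo--Nirenberg inequality,
\[
\|\nabla v_1\|_{H^{30}}\lesssim t^{\delta-1},\qquad
\|\nabla^2v_1\|_{W^{1,4}}\lesssim\|\psi\|_{W^{2,4}}\lesssim\|\psi\|_\infty^{1/2}\|\psi\|_{H^4}^{1/2}\le t^{\delta-3/2}.
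\]
As $W^{1,4}\subset L^\infty$ and $\|\nabla v_1\|_\infty\lesssim\|\nabla v_1\|_2^{1/7}\|\nabla^2v_1\|_4^{6/7}$, the claim for $v_1$ follows.

Differentiating \eqref{weq} in time gives $\|\partial_t^Mw\|_2\lesssim1$. Iterating $w=(i\lambda)^{-1}(\cT H-\partial_tw)$, we get
\[
\|\nabla v_2\|_2\lesssim\|w\|_{L^2(\lambda\ge L/2)}\lesssim\sum_{k<M}\|\partial_t^kH\|_2+L^{-M}\lesssim t^{-1-\sigma}.
\]
Repeated use of \eqref{ADN} gives $\|\nabla\chi(\Lambda/L)\tilde v\|_{H^{30}}\lesssim L^{30}\|\nabla\tilde v\|_2$, and so $\|\nabla v_2\|_{H^{30}}\lesssim L^{30}t^\delta$. By interpolation $\|\nabla v_2\|_{H^3}\lesssim t^{-3/2}$, which is enough.
\end{proof}

Next we split the profile into its early and recent parts,
\[
f^-=\int_1^t\chi(s/\tau)e^{i\lambda s}\cT H(s)\,ds,\qquad f^+=f-f^- .
\]
Both are bounded, are continuous off the origin, vanish on $\{\xi_3=0\}$, and satisfy \eqref{mirror}. Also $P_j(\omega)f_j^\pm=f_j^\pm$. We write $\lambda\partial_\lambda=\xi\cdot\nabla_\xi$ and $\|b\|_*=\|b\|_2+\|\lambda\partial_\lambda b\|_2$.

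\begin{lemma}\label{Lprof}
For $p\le2$ and every block $\cB$,
\begin{gather}
|(\lambda\partial_\lambda)^pf^-|\lesssim\lambda^{-1/2}\langle\lambda\rangle^{-5},\qquad
\|\nabla_\xi f^-\|_{L^2(\cB)}\lesssim\tau^{1-\sigma},\label{f-}\\
\|f^+\|_*+t^{1/60}\|(\lambda t)^{-1/4}f^+\|_*\lesssim\tau^{-\sigma}.\label{f+}
\end{gather}
\end{lemma}

\begin{proof}
By \eqref{Tform}, $f^-$ is a sum of terms $\mu_lJ[g]$, where
\[
J[g]=\iint e^{i\lambda\Phi}g\,dy\,ds,\qquad\Phi=s-\overline{k_l}\cdot y,\qquad g=\bigl(\chi(s/\nu)-\chi(2s/\nu)\bigr)H,
\]
and $\nu\ge1$ runs through $\tau,\tau/2,\dots$. We have $\operatorname{Im}\Phi\ge0$, $\partial_s\Phi=1$ and $S\Phi=\Phi$. Since $S$ is tangent to the boundary,
\[
\lambda J[g]=iJ[\partial_sg],\qquad\lambda\partial_\lambda J[g]=-J[(S+4)g].
\]
Split the integrand with the cutoff $\chi(\lambda|\Phi|)$, whose $S$-derivatives are bounded. On the complementary part, integrate by parts using $e^{i\lambda\Phi}=(i\lambda\Phi)^{-1}Se^{i\lambda\Phi}$. This gives
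\begin{equation}\label{NS}
|J[g]|\lesssim\sum_{k\le p}\iint\langle\lambda\Phi\rangle^{-p}|S^kg|\,dy\,ds\qquad(p\le24).
\end{equation}
As $|\operatorname{Re}k_l|\ge1/c_1$, a dyadic decomposition in $\lambda\operatorname{Re}\Phi$ shows that
\[
\int\langle\lambda\Phi\rangle^{-2}|g|\,dy\lesssim(1+\lambda^{-1/2})\|g\|_\sharp .
\]
Combining these facts with \eqref{hyp}, we obtain for $p\le2$
\begin{equation}\label{Jpt}
|(\lambda\partial_\lambda)^pJ[g]|+\nu^{-1}|J[y_3g]|\lesssim\nu^{-\gamma}\lambda^{-1/2}\langle\lambda\rangle^{-5}.
\end{equation}
Summing over $\nu$ proves the first estimate in \eqref{f-}.

For the second it suffices to show that $\|\nabla_\xi(\mu_lJ[g])\|_{L^2(\cB)}\lesssim\nu^{1-\sigma}$. If the derivative falls on $\mu_l$, then \eqref{Jpt} and $|\cB|\lesssim\lambda_0^3\rho_0^2$ give the bound $O(1)$. If it falls on the phase, it produces the factors $s$ and $y$, which are $O(\nu)$ on the support. By \eqref{coef} and \eqref{T1}, these terms are $O(\nu^{1-\sigma})$, except for the one containing $y_3$ when $(j,l)=(2,1)$. In that case we must prove
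\begin{equation}\label{crit}
\rho_0^{-1}\|J[y_3g]\|_{L^2(\cB)}\lesssim\nu^{1-\sigma}.
\end{equation}

By \eqref{Jpt} the left side is $O(\nu\lambda_0\langle\lambda_0\rangle^{-5})$. Since $\sigma<3/4$, we may therefore assume $\nu^{-3/4}\le\lambda_0\le\nu^{1/4}$. Put
\[
\rho_1=\max\{\rho_0,(\lambda_0\nu)^{-1/3}\},\qquad Y=C_1\nu\rho_1,
\]
with $C_1$ large, and split $g$ by the cutoff $\chi(y_3/Y)$. By \eqref{T2}, the part near the boundary contributes at most
\[
C\nu^{-\sigma}\min\{Y/\rho_0,\ Y^{3/2}\lambda_0^{1/2}\}\lesssim\nu^{1-\sigma}.
\]
On the other part $y_3\ge Y/2$. We use
\[
|\eta|\le c_1^{-1}+c_1\rho^2,\qquad|y'|\le|y|-\frac{y_3^2}{2|y|},\qquad|y|\le c_1s+R_*+\log s .
\]
Since $\nu\rho_1^2\ge\nu^{1/6}$, these inequalities give, for large $C_1$,
\[
\operatorname{Re}\Phi\ge c\,y_3^2/\nu-C\log(2\nu)-C\rho_0^2\nu-2\rho_0y_3\ge\nu\rho_1^2 .
\]
Hence $\lambda|\Phi|\ge(\lambda_0\nu)^{1/3}\ge\nu^{1/12}$. By \eqref{slab}, $\iint|S^kg|\lesssim\nu^{1/2}$. So \eqref{NS} with $p=24$ bounds this part of $J[y_3g]$ by $C\nu^{-1/2}$. Its contribution to \eqref{crit} is $O(\nu^{-1/2}\lambda_0^{3/2})=O(1)$. This proves \eqref{f-}.

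Finally, let $g=(1-\chi(s/\tau))H$. Then
\[
\lambda\partial_\lambda f^+=te^{i\lambda t}\cT g(t)-\int_1^te^{i\lambda s}\cT(S+4)g(s)\,ds .
\]
Thus $\|f^+\|_*\lesssim\tau^{-\sigma}$, and \eqref{slab} gives $|f^+|+|\lambda\partial_\lambda f^+|\lesssim t^{1/2}$. We use the first bound for $\lambda\ge t^{-4/5}$ and the second for $\lambda\le t^{-4/5}$. This yields
\[
\|(\lambda t)^{-1/4}f^+\|_*\lesssim t^{-1/20}\tau^{-\sigma}+t^{-3/4}\lesssim t^{-1/60}\tau^{-\sigma}.\qedhere
\]
\end{proof}

We return to physical space. Define the free waves and the evanescent wave by
\[
\cU_jb=\int e^{i(x\cdot\xi-c_j|\xi|t)}b\,d\xi,\qquad
\cV b=\int_{D_+}e^{i\lambda(k_1\cdot x-t)}\omega_3\,b\,d\xi\quad(\lambda=c_2|\xi|).
\]
By \eqref{phys} and \eqref{mirror},
\begin{equation}\label{rep}
\partial_x^\alpha\nabla\chi(\Lambda/L)\tilde v=\sum_\pm\operatorname{Re}\bigl(\cU_1b_1^\pm+\cU_2b_2^\pm+\cV b_3^\pm\bigr),
\end{equation}
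where, up to constant factors,
\[
b_j^\pm=\chi(\lambda/L)\,\xi^\alpha f_j^\pm\otimes\omega\quad(j=1,2),\qquad
b_3^\pm=\chi(\lambda/L)(\lambda k_1)^\alpha\,\frac{e_3\cdot f_2^\pm}{k_1\cdot k_2}\,k_1\otimes k_1 .
\]
Note that $\Pi_j(\omega)b_j^\pm=b_j^\pm$ for $j=1,2$. By Lemma \ref{Lprof} and \eqref{coef}, these amplitudes, and their products with polynomials in $\omega$, satisfy
\begin{gather}
\sum_{p\le2}|(\lambda\partial_\lambda)^pb^-|\lesssim\lambda^{-1/2}\langle\lambda\rangle^{-4},\qquad
\|\nabla_\xi b^-\|_{L^2(\cB)}\lesssim L\tau^{1-\sigma},\label{b-}\\
\|b^+\|_*+t^{1/60}\|(\lambda t)^{-1/4}b^+\|_*\lesssim L\tau^{-\sigma}.\label{b+}
\end{gather}

\begin{lemma}\label{Lsup}
In \eqref{rep}, the three terms with sign $-$ are $O(t^{-1})$ in $L^\infty(\Omega)$, and those with sign $+$ are $O(t^{\delta-1/2}\tau^{-\sigma})$.
\end{lemma}

\begin{proof}
For $\operatorname{Im}z\ge0$ and $p=1,2$, integration by parts gives
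\[
\Bigl|\int_0^\infty e^{i\lambda z}b\,\lambda^2d\lambda\Bigr|\lesssim\langle z\rangle^{-p}n_p(\omega),\qquad
n_p(\omega)=\sum_{k\le p}\int_0^L|(\lambda\partial_\lambda)^kb|\,(\lambda^2+\lambda^{2-p})\,d\lambda .
\]
In each term $\operatorname{Re}z=\omega\cdot\tilde x-t$, where $\tilde x$ is $x/c_j$ or $(x',0)/c_2$. For every $\tilde x$,
\[
\int_{S^2}\langle\omega\cdot\tilde x-t\rangle^{-2}d\omega\lesssim t^{-1}.
\]
For $b^-$ take $p=2$, and note that $n_2\lesssim1$. For $b^+$ take $p=1$, and use Cauchy--Schwarz in $\omega$ with $\|n_1\|_{L^2(S^2)}\lesssim L^{3/2}\|b^+\|_*$.
\end{proof}

\begin{lemma}\label{Learly}
We have
\[
\|\dd(\cU_jb_j^-)\|_{L^2(B_t)}\lesssim t^{\delta-1}\tau^{1-\sigma},\qquad
\|\cV b_3^-\|_{L^2(\Omega)}\lesssim t^{\delta-1}\tau^{1-\sigma}+t^{-3/4}.
\]
\end{lemma}

\begin{proof}
Let $b$ be an entry of $b_j^-$ times a polynomial in $\omega$, and let $1/p=1/2+\delta/10$. H\"older's inequality on each block gives
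\[
\|\nabla b\|_p\lesssim\sum_{\lambda_0\le L}\sum_{\rho_0}|\cB|^{\delta/10}L\tau^{1-\sigma}\lesssim L^2\tau^{1-\sigma}.
\]
Since $b$ is bounded and continuous off the origin, this gradient is also the distributional one. Therefore
\[
y_j\,\cU_jb-\cU_j[\omega b]=\frac i{c_jt}\,\cU_j[\nabla b].
\]
By the H\"older and Hausdorff--Young inequalities, the $L^2(B_t)$ norm of the right side is at most $Ct^{3\delta/10-1}\|\nabla b\|_p\lesssim t^{\delta-1}\tau^{1-\sigma}$. By induction on the degree, the same bound holds for $\pi(y_j)\cU_jb-\cU_j[\pi(\omega)b]$ for every fixed polynomial $\pi$. We apply this to $1-|y|^2$ and to the coefficients of $\Pi_j(y)$. With \eqref{dd} and $\|b\|_2\lesssim1$, the first estimate follows.

Now let $b=b_3^-$. By \eqref{b-}, $\|b\|_{L^2(\cB)}\lesssim\lambda_0\rho_0\langle\lambda_0\rangle^{-4}$. Split $b$ by the cutoff $\chi(\rho^2\lambda t)$. By \eqref{T3}, the part near the critical cone contributes at most
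\[
C\sum_{\lambda_0}\ \sum_{\rho_0\lesssim(\lambda_0t)^{-1/2}}\rho_0^{3/2}\lambda_0\langle\lambda_0\rangle^{-4}\lesssim t^{-3/4}.
\]
In the other part we integrate by parts, using $\omega_3e^{-i\lambda t}=i(c_2t)^{-1}\partial_{\xi_3}e^{-i\lambda t}$. There are no boundary terms, because $b=0$ at $\xi_3=0$ and the critical cone has been cut out. A derivative falling on the cutoff costs $O(\lambda^{-1}\rho^{-2})$. A derivative falling on $e^{-\lambda\rho x_3}$ costs $O(\lambda^{-1}\rho^{-2})\lambda\rho x_3$. So \eqref{T3} bounds this part by
\[
\frac Ct\sum_{t^{-1}\lesssim\lambda_0\le L}\ \sum_{(\lambda_0t)^{-1/2}\lesssim\rho_0\lesssim1}\bigl(\rho_0^{1/2}L\tau^{1-\sigma}+\rho_0^{-1/2}\langle\lambda_0\rangle^{-4}\bigr)\lesssim t^{\delta-1}\tau^{1-\sigma}+t^{-3/4}.\qedhere
\]
\end{proof}

\begin{lemma}\label{Lrecent}
With $d=t^{29/30}$ we have
\[
\|\dd(\cU_jb_j^+)\|_{L^2(B_t\cap\{q\le d\})}+\|\cV b_3^+\|_{L^2(\Omega)}\lesssim t^{\delta-1/60}\tau^{-\sigma}.
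\]
\end{lemma}

\begin{proof}
For the free waves we may assume that $t$ is large. Let $b$ be an entry of $b_j^+$ times a polynomial in $\omega$, normalized by $\|b\|_*=1$. Put $U=\cU_jb$ and $V=\cU_j[\omega b]$. Integration by parts in $\lambda$ shows that
\begin{equation}\label{acoustic}
x\cdot\nabla U-c_jt\dv V\quad\text{and}\quad x\cdot\nabla V-c_jt\nabla U\quad\text{are $O(1)$ in $L^2(\R^3)$.}
\end{equation}
Hence the divergence of $x(|U|^2+|V|^2)-2c_jt\operatorname{Re}(\overline UV)$ is $O(1)$ in $L^1$. Its flux through any sphere is therefore bounded:
\begin{equation}\label{flux}
\int_{|x|=r}\Bigl((r-c_jt)(|U|^2+|V|^2)+c_jt\,|V-\theta U|^2\Bigr)\,dS\lesssim1 .
\end{equation}
Integrating over $|r-c_jt|\le d$, we get
\[
\|V-y_jU\|_{L^2(|r-c_jt|\le d)}\lesssim(d/t)^{1/2}=t^{-1/60}.
\]
The induction on polynomials from Lemma \ref{Learly}, together with \eqref{dd} and \eqref{b+}, gives the claim on this shell.

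On the other shell we show that $U$ itself is $O((d/t)^{1/2})$ in $L^2$. For $j=2$ this follows from \eqref{flux}, since there $r-c_2t\gtrsim t$. For $j=1$, choose $c_2<c'<c''<c_1$ and a smooth cutoff $\phi(x/t)$ which is $1$ for $r\le c't$ and $0$ for $r\ge c''t$. We have $\dv V=i|\nabla|U$, and the commutator $[t|\nabla|,\phi(x/t)]$ is uniformly bounded on $L^2$. So \eqref{acoustic} gives
\[
c_1t\|\nabla(\phi U)\|_2\le c''t\|\nabla(\phi U)\|_2+C .
\]
Thus $\int_{|x|=r}|\phi U|^2dS\le2\|\phi U\|_2\|\nabla(\phi U)\|_2\lesssim1/t$, and it remains to integrate over $|r-c_2t|\le d$.

Finally let $b=b_3^+$. By \eqref{T3} with $\rho_*\sim(|\xi'|t)^{-1/2}$,
\[
\|\cV[\chi(\rho^2\lambda t)b]\|_2\lesssim\|(\lambda t)^{-1/4}b\|_2 .
\]
Let $\tilde b=(1-\chi(\rho^2\lambda t))b$. Let $U(s,x)$ be $\cV\tilde b$ with $t$ replaced by $s$ in the phase only. Then $SU$ has the same form, with amplitude $-(\lambda\partial_\lambda+3)\tilde b$. Since $\omega_3\,d\xi=c_2^{-1}d\lambda\,d\xi'$, Plancherel's theorem in $(s,x')$ gives
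\[
\int_\R\bigl(\|U(s)\|_2^2+\|SU(s)\|_2^2\bigr)ds\lesssim\int_{D_+}\frac{|\tilde b|^2+|\lambda\partial_\lambda\tilde b|^2}{\lambda\rho}\,d\xi\lesssim t\,\|(\lambda t)^{-1/4}b\|_*^2 .
\]
By the one-dimensional Sobolev inequality along the orbits of $S$, the left side controls $t\|U(t)\|_2^2$. Now \eqref{b+} finishes the proof.
\end{proof}

Let $X^+$ be the part of \eqref{rep} with sign $+$. Let $X^-$ be the part with sign $-$, plus $\partial_x^\alpha\nabla(v_1+v_2)$. By \eqref{three}, $X=X^-+X^+$. Plancherel's theorem and Lemmas \ref{Lsup} and \ref{Lrecent} give \eqref{recent}. Lemmas \ref{Lerr}, \ref{Lsup} and \ref{Learly} give the first two bounds in \eqref{early}. For the third, we use $|U|\le(t/\tau)\dd(U)$ on $\{q\ge\tau\}$ for the two free waves. The other terms are $O(t^\delta\tau^{-\sigma})$ in $L^2(\Omega)$. This proves Proposition \ref{Plin}. \qed

\appendix
\section{Proof of Lemma \ref{Lexp}}

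Since $\cG$ is bounded and $\Lambda$ is injective, it suffices to treat $\phi$ with compact support in $(0,\infty)$. The Fourier transform in $x'$ turns $A$ into a family of ordinary differential operators $A_{\xi'}$ on $x_3>0$, with the Dirichlet condition. Fix $\xi'$, and let $\tilde g$ be the transform of $g$. For $\lambda>0$ put $\eta=\xi'/\lambda$, and define $\zeta_1,\zeta_2$ as in Section 2.

For nonreal $z$, we obtain $(A_{\xi'}-z)^{-1}\tilde g$ by solving on the whole line and subtracting the decaying homogeneous solution with the same boundary value. The latter is given by projections of the form $R_1,R_2$. As $z\to\lambda^2\pm i0$, their denominator $k_1\cdot k_2$ has a nonzero limit. We saw this for $|\eta|\le1/c_2$, and for $|\eta|>1/c_2$ the limit is $|\eta|^2-|\zeta_1||\zeta_2|>0$.

The whole-line resolvent has only the integrable singularities $|z-c_j^2|\xi'|^2|^{-1/2}$. So the limits $U_\pm=(A_{\xi'}-\lambda^2\mp i0)^{-1}\tilde g$ exist off the two thresholds, and Stone's formula reads
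\begin{equation}\label{stone}
\phi(A_{\xi'}^{1/2})\tilde g=\frac1{2\pi i}\int_0^\infty\phi(\lambda)(U_+-U_-)\,2\lambda\,d\lambda .
\end{equation}
Beyond the support of $\tilde g$, the function $U_\pm$ is a sum of decaying exponentials and of terms $e^{i\xi_3x_3}b$. Here $\xi_3=\pm\lambda\zeta_j$ is real and $b\in\operatorname{Ran}P_j(\omega)$.

To find $b$, apply Green's formula to $U_\pm$ and $\Psi_j((0,x_3),\xi)p$, with $p\in\operatorname{Ran}P_j(\omega)$. Both vanish at $x_3=0$. For large $x_3$ the boundary form is constant, so only pairs of oscillating terms with equal frequencies contribute to it. The other oscillating terms of $\Psi_j$ have frequencies of the opposite sign. Thus only the pair $e^{i\xi_3x_3}p$, $e^{i\xi_3x_3}b$ remains. If $A(\xi)$ denotes the symbol of $A$, we get
\[
p^*\cF_jg(\xi)=-i\,p^*\partial_{\xi_3}A(\xi)\,b=-2ic_j^2\xi_3\,p^*b .
\]

The difference $U_+-U_-$ is a bounded solution of the homogeneous equation on the whole half-line. Its oscillating part is therefore
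\[
\sum_{j:\ \zeta_j>0}\ \sum_{\xi_3=\pm\lambda\zeta_j}\frac{i}{2c_j^2|\xi_3|}\,e^{i\xi_3x_3}\cF_jg(\xi).
\]
If $|\eta|<1/c_1$, there is no other term. If $|\eta|>1/c_2$, then $U_+=U_-$. In the remaining range there is one decaying term, a multiple of $e^{i\lambda\zeta_1x_3}k_1$. By the Dirichlet condition, its coefficient is minus the sum of the two oscillating coefficients. We insert this in \eqref{stone}, use $\lambda\,d\lambda=c_j^2|\xi_3|\,|d\xi_3|$, and invert the Fourier transform in $\xi'$. This gives \eqref{exp}.

The argument also shows that the left side of \eqref{mirror} is parallel to $k_1$, so it is fixed by $R_1$. For $\xi\in D_+$ we have $(\xi',-\xi_3)=\lambda k_2$, and hence $k_2\cdot\cF_2g(\xi',-\xi_3)=0$. Moreover,
\[
k_2\cdot\cF_2g(\xi)=(k_2-k_0)\cdot\cF_2g(\xi)=-\frac{2\omega_3}{c_2}\,e_3\cdot\cF_2g(\xi).
\]
This proves \eqref{mirror}. \qed

\end{document}
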